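\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Reconstruction without the linear growth condition]{A two-dimensional counterexample to Osterwalder--Schrader reconstruction without the linear growth condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a scalar Euclidean field on $\R^2$ whose Schwinger functions satisfy the original Osterwalder--Schrader axioms (E0)--(E4) but do not belong to any Wightman theory. Its four-point function is not the Laplace transform of a tempered distribution supported in the product of forward cones. The example also shows that the factorial bound in the linear growth condition is optimal.
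\end{abstract}

\maketitle

\section{Introduction}

In 1973, Osterwalder and Schrader \cite{OS1} proposed five axioms (E0)--(E4) for a sequence $(S_n)$ of Euclidean Green's functions: temperedness, Euclidean invariance, reflection positivity, symmetry, and clustering. They asserted that these axioms characterize the Schwinger functions of Wightman theories. The proof rested on a lemma about Laplace transforms in several variables that turned out to be false. In \cite{OS2} they recovered the reconstruction theorem under an extra hypothesis, the \emph{linear growth condition}. It holds, in particular, if
\begin{equation}\label{growth}
|S_n(f_1\otimes\cdots\otimes f_n)|\le \sigma_n\prod_{l=1}^n|f_l|
\end{equation}
for a fixed Schwartz norm $|\cdot|$ and constants $\sigma_n\le \alpha\,(n!)^{\beta}$. Whether (E0)--(E4) alone suffice was left open there. Other work changes the axioms on the Euclidean or the Minkowski side \cite{Glaser,NM,Zinoviev}. For conformal theories, Kravchuk, Qiao, and Rychkov proved that the four-point functions are tempered without using the growth condition; their article \cite{KQR} also reviews the problem. We know of no earlier counterexample in any space-time dimension $d\ge2$.

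Our purpose is to answer the question in the negative for $d=2$, and in a sharp form. Given \emph{any} sequence with $\log\sigma_n/(n\log n)\to\infty$, we construct a real scalar random field whose moments satisfy (E0)--(E4) and \eqref{growth}, but are not the Schwinger functions of a Wightman theory (Theorem \ref{t:main}). The construction uses Wick powers of unbounded degree, and it leaves the dimensions $d\geq3$ open.

Our use of the Laplace transform resembles that of Neyt and Vindas \cite{NV}. They test the boundedness of a whole family of generalized functions supported in an acute cone by one estimate for the Laplace transforms, used at a distance from the boundary of the tube that is adapted to the frequency in question. We need only the direct half of this principle, in its classical tempered form \cite{Vladimirov}. We build a family of theories with a mass $m\to\infty$ and uniform Euclidean bounds, whose Laplace transforms obey no common polynomial bound at distance $1/m$ from the boundary.

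Section \ref{s:prelim} contains the Laplace transform test. The theories are constructed in Section \ref{s:model}. They are of sine-Gordon type \cite{Frohlich}, and we treat them by an iterated Mayer expansion, following the methods of \cite{BK,GM}. In Section \ref{s:time} we show that a particle of mass $m$ produces, in unit real time, a light field whose size is a positive power of $m$, as in van Hove's model of a fixed source \cite{vanHove}. High Wick powers detect this field. Section \ref{s:main} assembles the family into a single scalar field.

\section{Preliminaries}\label{s:prelim}

We write $x=(x_0,x_1)\in\R^2$ and $e_0=(1,0)$. The pairing $(\cdot,\cdot)$ is bilinear, and $\|\cdot\|_1$ also denotes the total variation of a measure. We put $|f|=\|f\|_1+\|f\|_2$.

\subsection{Euclidean fields}
On test functions, measures, and random variables, $\theta$ denotes the reflection $x_0\mapsto-x_0$ combined with complex conjugation, and $T_\tau$ denotes translation by $\tau e_0$. A random variable is of \emph{positive time} if it depends only on the field in $\{x_0>0\}$.

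By a \emph{Euclidean field} we mean a real random tempered distribution, possibly with several components, having the following properties. Its law is Euclidean invariant. All its moments exist and are tempered. They factorize in the limit when one group of test functions is translated to infinity. Finally,
\[
\langle F',F\rangle=\E[\theta F'\cdot F]
\]
is positive semidefinite on the square integrable variables of positive time. The moments $S_n$ of a scalar Euclidean field satisfy (E0)--(E4). The form $\langle\cdot,\cdot\rangle$ defines a Hilbert space $\mathcal H$, with $\|F\|\le\|F\|_{L^2}$, on which $T_\tau=e^{-\tau H}$ for a self-adjoint operator $H\ge0$; see \cite[Chapter 6]{GJ}.

\subsection{Laplace transform}
Let $\Gamma=\{p\in\R^2:p_0\ge|p_1|\}^3$, a self-dual acute cone in $\R^6$. If $\mathcal W$ is a tempered distribution supported in $\Gamma$, then $\mathcal L\{\mathcal W;\zeta\}=(\mathcal W(p),e^{i\zeta\cdot p})$ is holomorphic on $\R^6+i\operatorname{int}\Gamma$, and for some $L$ and $N$
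\begin{equation}\label{laplace}
|\mathcal L\{\mathcal W;\zeta\}|\le L(1+|\zeta|)^N\bigl(1+\operatorname{dist}(\im\zeta,\partial\Gamma)^{-N}\bigr);
\end{equation}
see \cite{Vladimirov}. We call $S_4$ \emph{of Wightman type} if there is such a $\mathcal W$ with
\[
S_4(x^1,\dots,x^4)=\mathcal L\{\mathcal W;\zeta\},\qquad \zeta^l=\bigl(i(x_0^{l+1}-x_0^l),\,x_1^{l+1}-x_1^l\bigr),
\]
whenever $x^1_0<\dots<x^4_0$. This holds in every Wightman theory, by the spectral condition.

\begin{lemma}\label{l:test}
Let $\phi$ be a scalar Euclidean field whose four-point function is of Wightman type. There is $N$ with the following property. Let $m\ge2$ and $s=3/m$. Let $h,b$ be real test functions supported in the unit disc, with $\|h\|_1,\|b\|_1\le m$, such that $1/m\le x_0\le2/m$ on $\operatorname{supp}h$ and $x_0>0$ on $\operatorname{supp}b$. Let $\Psi$ be a vector of a Hilbert space containing $\mathcal H$, and suppose that
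\[
\gamma(\tau)=\langle\Psi,\phi(h)\,T_{s+\tau}\phi(b)\rangle
\]
extends holomorphically to $\re\tau>0$. Then $|\gamma(s+i)|\le m^N\|\Psi\|$.
\end{lemma}

\begin{proof}
The kernel $\mathcal K(\tau',\tau)=\langle\phi(h)T_{s+\tau'}\phi(b),\phi(h)T_{s+\tau}\phi(b)\rangle$ is an integral of $S_4$ over configurations whose time differences are at least $1/m$. It thus extends holomorphically to the product of two right half-planes, and \eqref{laplace} gives $|\mathcal K(s-i,s+i)|\le m^{2N}$ for a suitable $N$. For positive $\tau_l$ and complex $\alpha_l$,
\[
\Bigl|\sum_l\alpha_l\gamma(\tau_l)\Bigr|^2\le\|\Psi\|^2\sum_{l,l'}\overline{\alpha_{l'}}\alpha_l\mathcal K(\tau_{l'},\tau_l).
\]
By taking limits, the same inequality holds for linear combinations of derivatives at a point $\tau_1>0$. Choose $\tau_1$ with $|s+i-\tau_1|<\tau_1$, and apply it to the Taylor polynomials at $\tau_1$, evaluated at $s+i$. In the limit, $|\gamma(s+i)|^2\le\|\Psi\|^2\mathcal K(s-i,s+i)$.
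\end{proof}

\subsection{Gaussian fields}
Let $p_t$ be the kernel of $e^{t\Delta}$ and $C_M=(M^2-\Delta)^{-1}=\int_0^\infty e^{-M^2t}p_t\,dt$. Put $\omega_M=(M^2-\partial_1^2)^{1/2}$ and $\omega=\omega_1$. We write $\E_0$ and $\|\cdot\|_0$ for the expectation and the Hilbert space norm of a Gaussian Euclidean field. If $\psi$ has covariance $C_M$ and $g$ is supported in $\{x_0>0\}$, then
\begin{equation}\label{oneparticle}
\|\psi(g)\|_0=\Bigl\|(2\omega_M)^{-1/2}\int_0^\infty e^{-x_0\omega_M}g(x_0,\cdot)\,dx_0\Bigr\|_{L^2(\R)}.
\end{equation}

Let $X_1,\dots,X_n$ be centered, jointly Gaussian variables with covariance $c=\int_0^\infty\dot c_t\,dt$, where each matrix $\dot c_t$ is positive semidefinite. The formula of Brydges and Kennedy \cite{BK} states that the joint cumulant of the $\wick{e^{iX_l}}=e^{iX_l+c(l,l)/2}$ equals
\[
\sum_{\mathcal T}\int\exp\Bigl(-\sum_{l<l'}\int_{t(l,l')}^\infty\dot c_t(l,l')\,dt\Bigr)\prod_{ll'\in\mathcal T}\bigl(-\dot c_{t_{ll'}}(l,l')\,dt_{ll'}\bigr).
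\]
Here $\mathcal T$ runs over the trees on $\{1,\dots,n\}$, and $t(l,l')$ is the largest edge parameter on the path from $l$ to $l'$. For fixed $t$, the pairs with $t(l,l')\le t$ are those lying in a common component $I$ of the forest $\{t_{ll'}\le t\}$. A component with $|I|\ge2$ contributes at most $\frac12\sum_{l\in I}\dot c_t(l,l)$ to the exponent, and it has $|I|-1\geq|I|/2$ edges. Hence, if $\dot c_t(l,l)\le\beta_t$ for all $l$,
\begin{align}
|\operatorname{cum}(\wick{e^{iX_1}},\dots,\wick{e^{iX_n}})|&\le\sum_{\mathcal T}\prod_{ll'\in\mathcal T}\int_0^\infty|\dot c_t(l,l')|\,e^{\int_t^\infty\beta}\,dt,\label{tree1}\\
|\operatorname{cum}(e^{iX_1},\dots,e^{iX_n})|&\le\sum_{\mathcal T}\prod_{ll'\in\mathcal T}|c(l,l')|.\label{tree2}
\end{align}

\section{A family of nearly Gaussian Euclidean fields}\label{s:model}

From now on $\Lambda$ is a large parameter, and
\[
a=\Lambda^{-40},\qquad m=\Lambda^{4000},\qquad z=2m\Lambda a^{-3}\le m^{1.04}.
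\]
The constants in $\lesssim$ do not depend on $\Lambda$, and $o(1)$ refers to $\Lambda\to\infty$. Let $\mu_0$ be the law of independent Gaussian fields $\varphi,\chi,\tilde\chi$ with covariances $C_1,C_m,C_m$. Wick ordering always refers to $\mu_0$. For a disc $B$ centered at the origin, let $\mu_B$ be the probability measure proportional to $e^{-V_B}\mu_0$, where
\[
V_B=z\int_B\wick{\sin(a\varphi)(1-\cos a\chi)+\cos(a\varphi)(1-\cos a\tilde\chi)}\,dx.
\]
The first term is approximately $m\Lambda\varphi\chi^2$. By itself it would change the squared mass of $\varphi$ by an amount of order $\Lambda^2$, and the second term is there to cancel this change. Cancellations of this kind are known in particle physics \cite{Hook}.

Write $\Phi=(\varphi,\chi)$. For a pair $J=(J_1,J_2)$ of complex measures, put $\|J\|_1=\|J_1\|_1+\|J_2\|_1$ and $\CC J=(C_1J_1,C_mJ_2)$.

\begin{theorem}\label{t:model}
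Let $\Lambda$ be large. As $B\uparrow\R^2$, the finite-dimensional distributions of $\Phi$ under $\mu_B$ converge to those of a Euclidean field, whose law $\mu$ is invariant under $\chi\mapsto-\chi$. There is a holomorphic function $W$ on the ball $\|J\|_1<\Lambda^2$ such that
\[
|W|\le m^{-7/8},\qquad \E\,\wick{e^{\Phi(J)}}=e^{W(J)}\quad\text{for Schwartz }J.
\]
Moreover, within this ball:
\begin{enumerate}
\item[(i)] $W(J^n)\to W(J)$ if $\CC J^n\to\CC J$ in $L^1\cap L^2$;
\item[(ii)] $W(J+J'(\cdot-y))\to W(J)+W(J')$ as $|y|\to\infty$, for compactly supported $J,J'$.
\end{enumerate}
The corresponding functions $W_B$ for $\mu_B$ satisfy the same bound and \textup{(i)}, and they converge pointwise to $W$.
\end{theorem}

We first record what the theorem says about composite fields. For Schwartz $J^l$ with $\sum_l\|J^l\|_1<\Lambda^2$, it gives
\begin{equation}\label{moments}
\E\prod_l\wick{e^{\Phi(J^l)}}=\exp\Bigl(\sum_{l<l'}(J^l,\CC J^{l'})+W\Bigl(\sum_lJ^l\Bigr)\Bigr).
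\end{equation}

\begin{corollary}\label{c:wick}
For $k\ge1$, the Wick power $\wick{\varphi^k}$ exists under $\mu$. Put
\[
P_k=\wick{\varphi^k}-\E\,\wick{\varphi^k},\qquad\phi_k=\chi+P_k.
\]
Then $\phi_k$ is a centered Euclidean field. There are constants $D_k$, independent of $\Lambda$, with
\begin{equation}\label{Ln}
\|\chi(f)\|_{L^n(\mu)}+\|P_k(f)\|_{L^n(\mu)}\le D_kn^k|f|,\qquad n\ge1.
\end{equation}
\end{corollary}

\begin{proof}
In \eqref{moments}, let $J^l$ be a radial mollification of $(\lambda_l\delta_{x^l},0)$, where $|\lambda_l|=1/n$ and $1\le l\le n$. Extract the coefficient of $\prod_l\lambda_l^k$ by Cauchy's formula. By (i) and dominated convergence, the mixed moments of the mollified Wick powers converge as the mollifications are removed independently. So these powers converge in $L^2(\mu)$, and in every $L^n(\mu)$. By convexity of the exponential, the $n$-point function of the limit is at most
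\[
2(k!\,n^k)^n\Bigl(1+n^{-2}\sum_{l<l'}\bigl(e^{C_1(x^l-x^{l'})}-1\bigr)\Bigr)
\]
in modulus. Since $e^{C_1}-1\in L^1$, this proves \eqref{Ln} for $P_k$. The field $\chi$ is treated in the same way, as $C_m\le C_1$. Invariance and reflection positivity are inherited from $\mu$, and clustering follows from (ii).
\end{proof}

To prove Theorem \ref{t:model}, write $\varphi=\varphi_<+\varphi_>$, with independent summands of covariances $C_<=C_1-C_m$ and $C_m$. Note that
\[
0\le C_<\le C_<(0)=\frac{\log m}{2\pi},\qquad \|C_<\|_1+\|\nabla C_<\|_1\lesssim1.
\]
A \emph{cluster} $Q$ is a finite sequence of $|Q|\ge1$ points $x^l$ with charges $\pm a$. We also regard it as the measure $\sum_l\pm a\delta_{x^l}$. For a complex measure $\nu$ on clusters, put
\[
\|\nu\|_*=\int e^{2|Q|}\,d|\nu|(Q),\qquad I(\nu)=\sup_x\int|C_<Q(x)|\,e^{|Q|}\,d|\nu|(Q).
\]
Let $\nu^B$ be the restriction of $\nu$ to the clusters contained in $B$.

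\begin{lemma}\label{l:first}
There are measures $\nu_J$, depending holomorphically and Euclidean covariantly on $J$ for $\|J\|_1<\Lambda^2$, such that for Schwartz $J$
\begin{equation}\label{step1}
\E_0\bigl[e^{-V_B(\Phi+\CC J,\tilde\chi)}\mid\varphi_<\bigr]=\exp\int e^{i\varphi_<(Q)}\,d\nu^B_J(Q).
\end{equation}
They satisfy $I(\nu_0)+\|\nu_J-\nu_0\|_*\lesssim m^{-0.88}$. In the situations \textup{(i)} and \textup{(ii)} of Theorem \ref{t:model}, respectively,
\begin{equation}\label{nucont}
\|\nu_{J^n}-\nu_J\|_*\to0,\qquad\|\nu_{J+J'(\cdot-y)}-\nu_J-\nu_{J'(\cdot-y)}+\nu_0\|_*\to0.
\end{equation}
\end{lemma}

\begin{proof}
Let $(u,v)=\CC J$ and $w=e^{a(|u|+|v|)}$. By Jensen's inequality, $w$ is at most an average of translates of $\exp(a\Lambda^2C_1)$. This function is $\lesssim1+|mx|^{-1/10}$, because $a\Lambda^2\log m\to0$. Thus $\|w-1\|_2\lesssim1$, and the mean of $w^8$ over any square of side at least $1/m$ is $\lesssim1$.

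Expand the sines and cosines in $V_B$ into exponentials. Conditionally on $\varphi_<$, the exponent on the left of \eqref{step1} becomes an integral of finitely many Wick exponentials of $(\varphi_>,\chi,\tilde\chi)$. Their charge vectors have squared length at most $2a^2$. Each coefficient is $e^{\pm ia\varphi_<(x)}$ times a function of size $\lesssim zw(x)$. Take the cumulant series of this exponent and sum over the charges of $\chi$ and $\tilde\chi$. The result has the form $\int e^{i\varphi_<(Q)}d\nu_J^B$, and this defines $\nu_J$.

We apply \eqref{tree1} with the heat kernel decomposition of $C_m$ and $\beta_t=a^2e^{-m^2t}/(2\pi t)$. Each edge contributes $\lesssim D(m(x^l-x^{l'}))$, where
\[
D(x)=\int_0^\infty(1+t^{-1/10})e^{-t}p_t(x)\,dt\lesssim(1+|x|^{-1/5})e^{-|x|/2}.
\]
The Cauchy--Schwarz inequality on squares of side $1/m$ gives
\[
\sup_x\int D(m(x-y))w(y)\,dy\lesssim m^{-2}.
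\]
Suppose that a factor $e^{2n}\sum_lq(x^l)$, with $q\ge0$, is inserted in the $n$th term of the series. Integrate over the leaves of each tree, towards the marked vertex, and use that there are $n^{n-2}$ trees. The absolute integral of that term is then at most
\begin{equation}\label{marked}
L^nz\,(z/m^2)^{n-1}\int qw,
\end{equation}
with an absolute constant $L$.

Taking $q=1_B$ shows that the series converges absolutely. If the heat kernel integral is restricted to $t\ge\varepsilon$, the exponent in \eqref{step1} is a bounded variable, so the identity follows by analytic continuation in $z$. The bounds are uniform in $\varepsilon$, and they apply equally to four times the real part of the exponent. The regularized exponents converge in $L^2$. We may therefore let $\varepsilon\to0$, which proves \eqref{step1} and shows that $e^{-V_B}\in L^4(\mu_0)$.

We next examine small clusters for $J=0$. Clusters of one point have weight zero, since $\E_0\wick{1-\cos a\chi}=0$. The term of order two is
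\[
\frac{z^2}{2}e^{a^2C_<(0)}\iint\bigl(\cosh(a^2C_m(x-y))-1\bigr)e^{a^2C_m(x-y)}\cos\bigl(a\varphi_<(x)-a\varphi_<(y)\bigr)\,dx\,dy,
\]
because the contributions of $\chi$ and $\tilde\chi$ to a pair of equal charges cancel. So only the pairs $\pm a(\delta_x-\delta_y)$ occur, with density $\lesssim z^2D(m(x-y))$. Use $\|\nabla C_<\|_1\lesssim1$ for these pairs, and \eqref{marked} for $n\ge3$. This gives
\[
I(\nu_0)\lesssim z^2m^{-3}+z^3m^{-4}\lesssim m^{-0.88}.
\]

By \eqref{marked} with $q=a|v|$, we have $\|\nu_J-\nu_{(J_1,0)}\|_*\lesssim z/m^2$. Moreover, $\nu_{(J_1,0)}-\nu_0=(e^{i(Q,u)}-1)\nu_0$. Here the clusters with $n\ge3$ contribute $\lesssim z^3m^{-4}$, by \eqref{marked} with $q=a|u|$. The function $\nabla C_1$ is locally in $L^{4/3}$ and decays exponentially, so H\"older's inequality on unit squares yields
\[
\int a|u(x+y)-u(x)|\,w(x+y)w(x)\,dx\lesssim|y|.
\]
Hence the pairs contribute $\lesssim z^2m^{-3}$, and the bound for $\|\nu_J-\nu_0\|_*$ follows.

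The first limit in \eqref{nucont} is a consequence of \eqref{marked}, with $q=|\CC J^n-\CC J|$ and with $w$ the maximum of the two weights. In the second expression, each term carries a factor $\sum_{l,l'}|\CC J(x^l)|\,|\CC J'(x^{l'}-y)|$. Multiply it by
\[
e^{-|y|/4}\,e^{|x^l|/4}\,e^{|x^{l'}-y|/4}\prod_{ij\in\mathcal T}e^{|x^i-x^j|/4}\ge1.
\]
The growing factors are absorbed by the exponential decay of $\CC J$, $\CC J'$, and $D(m\,\cdot)$. For fixed $\Lambda$, the same tree integration then gives $O(e^{-|y|/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:model}]
Let $U_n(Q_1,\dots,Q_n)$ be the joint cumulant of the variables $e^{i\varphi_<(Q_l)}$. If $\bar\nu\ge0$ and $I(\bar\nu)\le1$, then
\begin{equation}\label{rooted}
\sum_{n\ge0}\frac1{n!}\int|U_{n+1}(Q,Q_1,\dots,Q_n)|\,d\bar\nu^{\otimes n}\le e^{|Q|}.
\end{equation}
Indeed, \eqref{tree2} bounds the left side by a sum over trees rooted at $Q$. The part $\Sigma_d(Q)$ coming from trees of height at most $d$ satisfies $\Sigma_0=1$ and, inductively,
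\[
\Sigma_{d+1}(Q)=\exp\int|(Q,C_<Q')|\,\Sigma_d(Q')\,d\bar\nu(Q')\le e^{|Q|}.
\]

Define
\[
W(J)=\sum_{n\ge1}\frac1{n!}\int U_n\,d\bigl(\nu_J^{\otimes n}-\nu_0^{\otimes n}\bigr),
\]
and define $W_B$ likewise with $\nu^B_J$ and $\nu^B_0$. As $I(\nu)\le\|\nu\|_*$, we may use \eqref{rooted} with $\bar\nu=|\nu_0|+|\nu_J-\nu_0|$. Telescoping the tensor powers shows that both series converge absolutely and are bounded by $\|\nu_J-\nu_0\|_*\le m^{-7/8}$. They are holomorphic, and $W_B\to W$ by dominated convergence. The same estimate shows that the sums are Lipschitz functions of $\nu_J$ for $\|\cdot\|_*$. Together with \eqref{nucont}, this proves (i).

The exponent on the right of \eqref{step1} is bounded, and its cumulant series converges absolutely by \eqref{rooted}. The Gaussian translation formula therefore gives
\[
\int\wick{e^{\Phi(J)}}\,d\mu_B=\frac{\E_0\,e^{-V_B(\Phi+\CC J,\tilde\chi)}}{\E_0\,e^{-V_B}}=e^{W_B(J)}.
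\]
It follows that the finite-dimensional distributions converge, and Minlos' theorem provides $\mu$. This measure is Euclidean invariant because $W$ is. Each $V_B$ is even in $\chi$, and it is the sum of a variable of positive time and its reflection. Thus $\mu_B$ is even in $\chi$ and reflection positive, and so is $\mu$.

It remains to prove (ii), which implies clustering. Put $\nu'=\nu_J-\nu_0$ and $\nu''_y=\nu_{J'(\cdot-y)}-\nu_0$. By \eqref{nucont}, we may replace $\nu_{J+J'(\cdot-y)}$ by $\nu_0+\nu'+\nu''_y$. We must show that the sum of the terms containing both $\nu'$ and $\nu''_y$ tends to zero. The function $x\mapsto\int|C_<Q(x)|e^{|Q|}d|\nu''_0|$ is uniformly small and vanishes at infinity. So every sequence tending to infinity has a subsequence $(y_n)$ for which
\[
\bar\nu=|\nu_0|+|\nu'|+\sum_n|\nu''_{y_n}|
\]
satisfies $I(\bar\nu)\le1$. Integrating \eqref{rooted} against $|\nu'|$ shows that the mixed terms are summable over $n$. Hence they tend to zero.
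\end{proof}

\section{The real time evolution of a heavy particle}\label{s:time}

Fix a non-negative $\vartheta\in C_c^\infty(1,2)$, symmetric about $3/2$, with $\int\vartheta=1$. Fix also a real $f_0\in C_c^\infty(\R)$ with $\|f_0\|_2=1$. Put $s=3/m$, $\tau_0=3m^{-1}\log\Lambda$, and
\begin{gather*}
\eta(x_0)=m\vartheta(m(x_0-\tau_0)),\qquad f(x_1)=m^{1/6}f_0(m^{1/3}x_1),\\
\psi_0=(2m)^{-1/2}e^{mx_0}f,\qquad b=2m\eta\psi_0,\qquad h(x)=m^2\vartheta(mx_0)\vartheta(mx_1).
\end{gather*}
Then $\|b\|_1\lesssim\Lambda^3m^{1/3}$ and $\|b\|_2\lesssim\Lambda^3m$. The same bounds hold for $\tilde b=\eta'\psi_0$. The goal of this section is the next estimate.

\begin{theorem}\label{t:large}
There is a variable $\Psi\in L^4(\mu)$ of positive time, odd in $\chi$ and with $\|\Psi\|=1+o(1)$, such that the following holds for each fixed $k\ge5000$. The function
\[
\gamma_k(\tau)=\langle\Psi,\phi_k(h)\,T_{s+\tau}\phi_k(b)\rangle
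\]
extends holomorphically to $\re\tau>0$, and
\[
\lim_{\Lambda\to\infty}\Lambda^{-k}|\gamma_k(s+i)|=e^{-6}\beta_0^k,\qquad\beta_0=\frac1{2\pi}\int_\R\frac{1-\cos\sqrt{1+p^2}}{1+p^2}\,dp>0.
\]
\end{theorem}

The proof takes three lemmas. The first one reduces norms in $\mathcal H$ to Gaussian computations. We consider expressions
\[
F=\int\wick{e^{\Phi(J)}}\,d\pi(J),
\]
where $\pi$ is a finite complex measure carried by those $J$ that are supported in $\{x_0\ge1/m\}$ and satisfy $\|J\|_1\le1/\Lambda$. Let $[F]$ be the infimum of $\|\pi\|_1$ over such representations. By Cauchy's formula, a Wick product of $n$ factors $\Phi(J^l)$ with these supports has $[F]\le(n\Lambda)^n\prod_l\|J^l\|_1$. Ordinary products are rewritten by Wick's theorem.

\begin{lemma}\label{l:compare}
Let $j$ be a Schwartz function supported in $\{x_0\ge1/m\}$, with $\|j\|_1\le\Lambda^2/4$. Suppose that $u=C_1(j+\theta j)$ satisfies $\|u\|_\infty\le\Lambda$. Put $G=\wick{e^{\varphi(j)}}$ and $|F|_u=\|F(\varphi+u,\chi)\|_0$. Then $FG$ defines a vector of $\mathcal H$, as the limit of its mollified versions, and
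\[
\|FG\|^2=\|G\|_0^2\,\bigl(|F|_u^2+O(m^{-7/8}[F]^2)\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{moments}, the scalar product of $\wick{e^{\Phi(J')}}\,G$ and $\wick{e^{\Phi(J)}}\,G$ is
\begin{equation}\label{gram}
\|G\|_0^2\exp\bigl((\theta J',\CC J)+(J_1+\theta J'_1,u)\bigr)\,e^{W(J+\theta J'+(j+\theta j,0))}.
\end{equation}
The supports of $J$ and $\theta J'$ are separated, so Theorem \ref{t:model}(i) gives convergence when mollifications are removed. The first exponent is bounded by $\Lambda^{-2}C_1(2e_0/m)+2\lesssim1$. The last factor is $1+O(m^{-7/8})$. If it is replaced by $1$, integration over $J$ and $J'$ gives $\|G\|_0^2|F|_u^2$.
\end{proof}

Let $\rho(x)=a^{-2}\vartheta(x_0/a)\vartheta(x_1/a)$. For $0\le t\le1$, define
\[
j_t=\Lambda\,\frac{e^{-it\omega}-1}{\omega}\,\rho,\qquad G_t=\wick{e^{\varphi(j_t)}},\qquad n_t=(\partial_0-\omega)j_t.
\]
Write $\|g\|_{-1}^2=(\bar g,C_1g)$. The symbols of $\omega^{-1}$ and $(e^{-it\omega}-1)/\omega$ are bounded in $H^1(\R)$, so these operators are bounded on $L^1$. Also, $C_1$ acts in the variable $x_0$ with kernel $e^{-|x_0|\omega}/(2\omega)$. Consequently,
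\begin{equation}\label{jbounds}
\|C_1j_t\|_\infty\le\frac\Lambda2,\qquad\|j_t\|_1+\|j_t\|_{-1}\lesssim\Lambda,\qquad\|n_t\|_1+\|n_t\|_{-1}\lesssim\Lambda a^{-2}.
\end{equation}
In particular, Lemma \ref{l:compare} applies to $j_t$ and to $T_sj_t$.

The factor $G_t$ will describe the field emitted by the particle, up to frequency $1/a$. Higher frequencies require a small correction, given by the following kernel.

\begin{lemma}\label{l:kernel}
There are real functions $K$ and $r$, supported in $\{x_0\ge-\tau_0+1/m\}$, such that
\begin{equation}\label{Keq}
(\Delta-2m\partial_0)K=2m\bigl(K+\Lambda(\delta-\rho)+r\bigr)
\end{equation}
and
\begin{gather*}
\|r\|_1+\|r\|_{-1}\lesssim\Lambda^{-5}\log\Lambda,\\
\|K\|_1\lesssim\Lambda,\qquad\|\nabla K\|_1\lesssim\Lambda m^{1/2},\qquad\|K\|_2\lesssim\Lambda m^{1/4},\\
\|K\|_{-1}+|(K,C_1)|\lesssim\Lambda^{-9},\qquad\sup_{y,t}|(K(\cdot-y),C_1n_t)|\lesssim\Lambda^{-8}.
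\end{gather*}
\end{lemma}

\begin{proof}
With $M^2=m^2+2m$, consider the probability density
\[
E(x)=\int_0^\infty e^{-\lambda}p_{\lambda/2m}(x-\lambda e_0)\,d\lambda=2me^{mx_0}C_M(x).
\]
Its Fourier transform is $(1+ip_0+|p|^2/2m)^{-1}$, so that $(2m+2m\partial_0-\Delta)E=2m\delta$ and $\|E\|_2\lesssim m^{1/4}$. The first formula for $E$ gives $\|\nabla E\|_1\lesssim m^{1/2}$. The second shows that, for $x_0\le-1/m$,
\[
E\lesssim me^{2mx_0},\qquad|\nabla E|\lesssim mE,\qquad\int E\,dx_1\le e^{2mx_0}.
\]
Let $\kappa(x_0)=\int_{-\infty}^{m(x_0+\tau_0)}\vartheta$, and put
\[
K=-\Lambda(\kappa E)*(\delta-\rho),\qquad r=\Lambda r_0*(\delta-\rho),\qquad r_0=\frac{(2m\kappa'-\kappa'')E-2\kappa'\partial_0E}{2m}.
\]
Then \eqref{Keq}, the support condition, and the second line of estimates hold.

If $\|g\|_1\le\epsilon$ and $\|g\|_\infty\le\epsilon m^2$, then $\|C_1g\|_\infty+\|g\|_{-1}\lesssim\epsilon\log m$. This applies to $r_0$ with $\epsilon\lesssim e^{-2m\tau_0}=\Lambda^{-6}$, which proves the bounds for $r$. It also applies to $(1-\kappa)E$ with $\epsilon\lesssim1/m$. In the last line of estimates we may therefore replace $\kappa$ by $1$. Then
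\[
|\widehat K(p)|\lesssim\Lambda\,\frac{(a|p|)^{1/4}}{(1+p_0^2)^{1/2}},\qquad|\widehat{n_t}(p)|\le2\Lambda\,\frac{(1+|p|^2)^{1/2}}{(1+p_1^2)^{1/2}}.
\]
With these majorants, the integrals of $|\widehat K|^2$, $|\widehat K|$, and $|\widehat K(-p)\widehat{n_t}(p)|$ against $(1+|p|^2)^{-1}dp$ converge. Since $a^{1/4}=\Lambda^{-10}$, the remaining bounds follow.
\end{proof}

Let $X=\chi(b)$. As $\|(\omega_m-m)f\|_2\lesssim m^{-1/3}$, formula \eqref{oneparticle} gives
\begin{equation}\label{Xnorm}
\|X\|_0\to1,\qquad\|T_sX\|_0\to e^{-3},\qquad\|\chi(\tilde b)\|_0\lesssim m^{-1};
\end{equation}
for the last bound, integrate by parts in $x_0$. By Lemma \ref{l:compare} with $j=0$, the two limits also hold for the norm of $\mathcal H$.

\begin{lemma}\label{l:evolution}
There is a number $c$, with $|c|\,\|G_1\|_0\to1$, such that
\[
\|cXG_1-e^{-i(H-m)}X\|\to0.
\]
\end{lemma}

\begin{proof}
For a kernel $g$, write $\varphi_g(y)=\varphi(g(\cdot-y))$. Put
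\[
\xi=\varphi_K,\qquad\psi=\psi_0(1+\xi),\qquad A=\chi(2\eta\,\partial_0\psi+\eta'\psi).
\]
On the support of $\eta$, the field $\xi$ involves only times $\ge2/m$. We have $A=X+Y$, where
\[
Y=\chi(\tilde b)+\int\chi\,\bigl\{(b+\tilde b)\xi+m^{-1}b\,\partial_0\xi\bigr\}.
\]

\emph{Step 1: the equation for $AG_t$.} The operator $H$ acts on $AG_t$ as the derivation $\mathsf H=-\frac{d}{d\tau}T_\tau|_{\tau=0}$. The derivatives in $\tau$ and in $t$ exist in $\mathcal H$, by \eqref{gram}. Translating $A$ by $\tau$ amounts to translating $\eta$ and multiplying by $e^{-m\tau}$. Hence
\begin{align*}
(\mathsf H-m)A&=\chi(2\eta'\partial_0\psi+\eta''\psi)\\
&=\chi\bigl(\eta(m^2-\Delta)\psi\bigr)-\chi\bigl((m^2-\Delta)(\eta\psi)\bigr).
\end{align*}
The last term is governed by the field equation
\begin{equation}\label{eom}
\Bigl(\chi\bigl((m^2-\Delta)(\eta\psi)\bigr)+za\int\eta\psi\,\wick{\sin a\varphi\,\sin a\chi}\Bigr)G_t=0\quad\text{in }\mathcal H.
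\end{equation}
To verify it, mollify $K$ and work with $\mu_B$. Pair the left side with its reflection, and integrate by parts in the Gaussian variable $\chi$, in the direction $\eta\psi$. The result is zero, because $\psi$ and $G_t$ do not depend on $\chi$, and the reflected factor involves only negative times. By \eqref{gram} and Theorem \ref{t:model}, we may let $B\uparrow\R^2$ and remove the mollification.

Now $za^3=2m\Lambda$, and \eqref{Keq} reads
\[
(\Delta+2m\partial_0)\xi=2m\bigl(\xi+\Lambda(\varphi-\varphi_\rho)+\varphi_r\bigr).
\]
Furthermore, $i\partial_tj_t=\omega j_t+\Lambda\rho$. With $\epsilon_t=\Lambda(\rho,C_1j_t)$, this gives
\[
(\mathsf H-i\partial_t)G_t=\bigl(\varphi(n_t)-(n_t,C_1j_t)-\Lambda\varphi(\rho)+\epsilon_t\bigr)G_t.
\]
Set $R=a^{-2}\,\wick{\sin a\varphi\,\sin a\chi}-\varphi\chi$. When these identities are combined, the two terms $\Lambda\int b\varphi\chi$ cancel. We obtain
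\begin{equation}\label{approx}
(H-m-i\partial_t-\epsilon_t)(AG_t)=F_tG_t\quad\text{in }\mathcal H,
\end{equation}
where
\begin{align*}
F_t={}&\int b\chi\,\bigl\{\Lambda(\varphi_\rho-\varphi(\rho))-\xi-\varphi_r+\Lambda\varphi\xi\bigr\}+\Lambda\int b(1+\xi)R\\
&-\frac1{2m}\int\chi\,\bigl\{(1+\xi)\,\partial_1^2b+2\,\partial_1\xi\,\partial_1b\bigr\}\\
&-\Lambda\varphi(\rho)Y+\bigl(\varphi(n_t)-(n_t,C_1j_t)\bigr)A.
\end{align*}

\emph{Step 2: the Gaussian estimate.} Let $u=C_1(j_t+\theta j_t)$. We claim that $|F_t|_u\to0$, uniformly in $t$. For $g,g'$ supported in $\{x_0\ge1/m\}$, the bounds \eqref{jbounds} and Wick's theorem give
\begin{gather*}
|\varphi(g)|_u\lesssim\Lambda\min(\|g\|_1,\|g\|_{-1}),\\
|\varphi(g)\varphi(g')|_u\lesssim|\varphi(g)|_u\,|\varphi(g')|_u+|(g,C_1g')|.
\end{gather*}
If $\Xi(y)$ depends only on $\varphi$, then
\begin{equation}\label{schur}
\Bigl|\int g\chi\,\Xi\Bigr|_u\le m^{-1}\|g\|_2\sup_{y\in\operatorname{supp}g}|\Xi(y)|_u.
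\end{equation}
Indeed, $\varphi$ and $\chi$ are independent under $\mu_0$. Reflecting one of two points of positive time decreases $C_m(y-y')$, and $\|C_m\|_1=m^{-2}$. For $g=b$ and $g=\tilde b$, the factor $m^{-1}\|g\|_2$ is $\lesssim\Lambda^3$.

Let $y\in\operatorname{supp}b$. Then $\|\rho(\cdot-y)-\rho\|_{-1}\le|y|\,\|\rho\|_2\lesssim m^{-1/3}/a$, and Lemma \ref{l:kernel} yields
\begin{gather*}
|\xi(y)|_u\lesssim\Lambda^{-8},\qquad|\nabla\xi(y)|_u\lesssim\Lambda^2m^{1/4},\qquad|\varphi_r(y)|_u\lesssim\Lambda^{-4}\log\Lambda,\\
|\varphi(y)\xi(y)|_u+|\varphi(\rho)\xi(y)|_u+m^{-1}|\varphi(\rho)\,\partial_0\xi(y)|_u\lesssim\Lambda^{-7}.
\end{gather*}
By \eqref{schur} and \eqref{Xnorm}, the first term of $F_t$ is $O(\Lambda^{-1}\log\Lambda)$, the third is $O(\Lambda^3m^{-1/3})$, and the fourth is $O(\Lambda^{-3})$. In the same way, $|Y|_u\to0$.

For the second term, write
\[
R=\bigl(a^{-1}\wick{\sin a\varphi}-\varphi\bigr)\chi+a^{-1}\wick{\sin a\varphi}\,\bigl(a^{-1}\wick{\sin a\chi}-\chi\bigr).
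\]
We have $|(1+\xi(y))\,\wick{e^{\lambda\varphi(y)}}|_u\lesssim1$ for $|\lambda|\le1/\Lambda$. By Cauchy's estimates, the two factors depending on $\varphi$, multiplied by $1+\xi$, are $O(a^2\Lambda^3)$ and $O(\Lambda)$. The last bracket has covariance $a^{-2}\sinh(a^2C_m)-C_m$, which is $\lesssim a^4C_m$ at distances $\ge2/m$. The proof of \eqref{schur} thus bounds the second term by $O(a^2\Lambda^7)$.

Finally, \eqref{oneparticle} shows that $\|\varphi(n_t)\|_0=0$. In particular $(n_t,C_1\theta j_t)=0$, so the shift by $u$ turns $\varphi(n_t)-(n_t,C_1j_t)$ into $\varphi(n_t)$. A Wick product containing this factor has norm zero. What remains of the fifth term are the contractions of $\varphi(n_t)$ with $\xi$ and with $m^{-1}\partial_0\xi$. They are $O(\Lambda^{-8})$, by Lemma \ref{l:kernel} and \eqref{jbounds}. So this term is $O(\Lambda^{-5})$, and the claim is proved.

\emph{Step 3: Duhamel's formula.} The $L^1$ bounds for $b,\tilde b,K,\nabla K,r$, and $n_t$ give
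\[
[X]+[Y]+[F_t]\lesssim\Lambda^{100}m^{1/3}.
\]
Here the factor $m^{1/3}$ comes from $b$ and $\tilde b$. The largest other factor is $a^{-2}=\Lambda^{80}$, which occurs at most once in each term. Since $\Lambda^{200}m^{2/3-7/8}\to0$, Lemma \ref{l:compare} shows that, uniformly in $t$,
\[
\|F_tG_t\|+\|YG_t\|=o(1)\|G_t\|_0,\qquad\|AG_t\|=(1+o(1))\|G_t\|_0.
\]
Put $c(t)=\exp(-i\int_0^t\epsilon_{t'}\,dt')$ and $N_t=|c(t)|\,\|G_t\|_0$. As $G_0=1$, equation \eqref{approx} gives
\[
\|c(t)AG_t-e^{-it(H-m)}A\|\le\int_0^t|c(t')|\,\|F_{t'}G_{t'}\|\,dt'=o(1)\sup_{t'}N_{t'}.
\]
The two vectors on the left have norms $(1+o(1))N_t$ and $1+o(1)$. Hence $N_t\to1$ uniformly, and the lemma holds with $c=c(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:large}]
Take $\Psi=cXG_1$, which lies in $L^4(\mu)$ by \eqref{moments}. The function $h$ is symmetric about $x_0=s/2$. So translation invariance gives
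\[
\gamma_k(\tau)=\langle\phi_k(h)\,T_s\Psi,\,e^{-\tau H}\phi_k(b)\rangle,
\]
and this is holomorphic for $\re\tau>0$. Since $\mu$ is even in $\chi$,
\begin{equation}\label{twoterms}
\gamma_k(\tau)=\langle P_k(h)\,T_s\Psi,\,e^{-\tau H}X\rangle+\langle\chi(h)\,T_s\Psi,\,e^{-\tau H}P_k(b)\rangle.
\end{equation}
We apply Lemma \ref{l:compare} with $j=T_sj_1$, noting that $\|T_sG_1\|_0\le\|G_1\|_0$. For $F=\chi(h)T_sX$ it gives $\|\chi(h)T_s\Psi\|\lesssim\Lambda^3$. By \eqref{Ln}, the second term of \eqref{twoterms} is therefore $O(\Lambda^6m)=o(\Lambda^k)$.

For the first term, compute $u=C_1(j+\theta j)$ by Fourier transformation in $x_1$. Dominated convergence shows that, uniformly on $\operatorname{supp}h$,
\[
\Lambda^{-1}u\longrightarrow2\re\frac1{2\pi}\int_\R\frac{e^{-i\sqrt{1+p^2}}-1}{2(1+p^2)}\,dp=-\beta_0.
\]
On that set $\|\wick{\varphi^l}(y)\|_0\lesssim(\log m)^{l/2}$ for $l\le k$. Also, $|\E\,\wick{\varphi^k}|\le2\,k!$. By the binomial formula, $F=(\Lambda^{-k}P_k(h)-(-\beta_0)^k)\,T_sX$ satisfies $|F|_u\to0$. Moreover, $[F]\lesssim\Lambda^4m^{1/3}$, with a constant depending on $k$. Lemma \ref{l:compare} now gives
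\[
\|\Lambda^{-k}P_k(h)\,T_s\Psi-(-\beta_0)^ke^{-sH}\Psi\|\to0.
\]
Together with Lemma \ref{l:evolution}, this yields
\[
\Lambda^{-k}|\gamma_k(s+i)|=\beta_0^k\,\|e^{-sH}X\|^2+o(1)=e^{-6}\beta_0^k+o(1).\qedhere
\]
\end{proof}

\section{The counterexample}\label{s:main}

The constants $D_k$ of Corollary \ref{c:wick} do not depend on $\Lambda$, whereas the quantity in Theorem \ref{t:large} grows like $m^{k/4000}$. We now let both $k$ and $\Lambda$ tend to infinity.

\begin{theorem}\label{t:main}
Let $(\sigma_n)_{n\ge1}$ be positive numbers with $\log\sigma_n/(n\log n)\to\infty$. There is a real scalar random tempered distribution $\phi$ on $\R^2$ whose moments $S_n$ have the following properties.
\begin{enumerate}
\item[(i)] They satisfy the Osterwalder--Schrader axioms \textup{(E0)--(E4)}.
\item[(ii)] For all $n\geq1$ and all $f_1,\dots,f_n\in\mathcal S(\R^2)$,
\[
|S_n(f_1\otimes\cdots\otimes f_n)|\le\sigma_n\prod_{l=1}^n\bigl(\|f_l\|_1+\|f_l\|_2\bigr).
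\]
\item[(iii)] $S_4$ is not of Wightman type. In particular, the $S_n$ are not the Schwinger functions of any Wightman theory.
\end{enumerate}
\end{theorem}

By \cite{OS2}, no such field exists if $\log\sigma_n/(n\log n)$ is bounded above. Thus the constant exponent $\beta$ in the linear growth condition cannot be replaced by any sequence tending to infinity.

\begin{proof}
For every $k$ we have $\sigma_n^{1/n}/n^k\to\infty$. So the numbers
\[
c_k=2^{-k}\inf_{n\ge1}\frac{\sigma_n^{1/n}}{D_kn^k}
\]
are positive. For each $k\ge5000$, use Theorem \ref{t:large} to choose $\Lambda_k$ so large that, in the theory with $\Lambda=\Lambda_k$ and $m=m_k=\Lambda_k^{4000}$,
\begin{equation}\label{choice}
\|\Psi\|\le2,\qquad c_k^2\,|\gamma_k(s+i)|\ge\Lambda_k^{k/2}=m_k^{k/8000}.
\end{equation}
We also take $\Lambda_k$ large enough for $h$ and $b$ to meet the conditions of Lemma \ref{l:test}. Realize these theories independently, let $\phi_k$ be the field of Corollary \ref{c:wick} in the $k$th one, and set
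\[
\phi=\sum_{k\ge5000}c_k\phi_k.
\]
By \eqref{Ln}, the series for $\phi(f)$ converges in every $L^n$, and $\|\phi(f)\|_{L^n}\le\sigma_n^{1/n}|f|$. Minlos' theorem makes $\phi$ a random tempered distribution, and H\"older's inequality gives (ii).

The product measure is Euclidean invariant and reflection positive. The moments of each partial sum cluster, and the convergence of the series is uniform under translations of the test functions. Hence $\phi$ is a Euclidean field, which proves (i).

Let $\Psi,h,b,s$ be the objects of the $k$th theory. The theories are independent, each $\phi_l$ is centered, and $\E\Psi=0$. Therefore
\[
\langle\Psi,\phi(h)\,T_{s+\tau}\phi(b)\rangle=c_k^2\,\gamma_k(\tau),\qquad\tau>0.
\]
If $S_4$ were of Wightman type, Lemma \ref{l:test} and \eqref{choice} would give $m_k^{k/8000}\le2m_k^N$, with $N$ independent of $k$. This is false for large $k$, and (iii) follows.
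\end{proof}

\end{document}
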